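\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{leftmargin=9mm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Superquadratic gradient growth]{Superquadratic gradient growth for an open set of 2D Euler flows without boundary}
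\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Euler equation on the whole plane, with smooth and compactly supported vorticity that is odd in $x_2$ and nonnegative for $x_2>0$. For an open set of such data, we prove that $\|\nabla\omega(t)\|_{L^\infty}/t^2\to\infty$ and $\|\nabla\omega(t)\|_{L^2}/t^{3/2}\to\infty$ as $t\to\infty$. The best previous rate, both for compactly supported smooth vorticity and for open sets of smooth data without boundary, was superlinear. Our data lie near the Sadovskii vortex patch, and their gradient grows exponentially unless the dipole keeps shedding vorticity forever. The main step is to show that the saddle point behind the dipole can lose its hyperbolicity at scale $r$ only by shedding circulation at a rate of order $r^2$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of smooth solutions to the incompressible Euler equation on $\RR^2$,
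\begin{equation}\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
We find an open set of compactly supported initial vorticities for which $\|\nabla\omega(t)\|_{L^\infty}$ grows faster than $t^2$, at all large times.

\subsection{Previous works on gradient growth}

Smooth solutions of \eqref{euler} are global, and their vorticity gradient grows at most double exponentially \cite{Wo,Yud}. Much less is known about lower bounds, especially when there is no boundary. The following works are the closest to ours.

\begin{itemize}[leftmargin=\parindent]
\item Denisov \cite{Den} constructed smooth symmetric solutions on $\TT^2$ with superlinear gradient growth. His argument uses a box around a saddle point, on whose sides the flux has a fixed sign.

\smallskip
\item Kiselev and \v Sver\'ak \cite{KS} obtained double exponential growth on the boundary of a disc. Their mechanism is the logarithmically large strain of the Bahouri--Chemin cross \cite{BC}. On $\TT^2$, Zlato\v s \cite{Z} obtained exponential growth of $\nabla\omega$ for $C^{1,\alpha}$ data, and of $\nabla^2\omega$ for smooth data.

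\smallskip
\item For smooth compactly supported vorticity on $\RR^2$, Choi and Jeong \cite{CJ} proved linear growth near the Lamb dipole. Chen and Sun \cite{CS} obtained linear growth for small perturbations of general odd, one-signed data.

\smallskip
\item Jeong, Yao and Zhou \cite{JYZ} proved that $\int_0^\infty\|\nabla\omega(t)\|_{L^\infty}^{-1}dt<\infty$ for an open set of data on $\TT^2$. They proved the same on $\RR^2$, for an open set of odd, one-signed data near the Lamb dipole. Their paper is the starting point of ours.

\smallskip
\item Alazard and Said \cite{AS} showed that the gradient is unbounded in time for generic data, in the sense of Baire category.

\smallskip
\item Chen and Zhang \cite{CZ} constructed a finite-energy solution on $\RR^2$ with almost exponential growth, and an infinite-energy solution with double exponential growth. Each of their two data consists of infinitely many pieces placed farther and farther apart.
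\end{itemize}

Thus, to our knowledge, the superlinear rate of \cite{JYZ} has remained the best one in two settings. This leads to two questions about smooth data without boundary.
\begin{enumerate}[label=(\alph*)]
\item Can the superlinear rate be improved by a power of $t$ for compactly supported vorticity?
\item Can it be improved by a power of $t$ for an open set of data?
\end{enumerate}
We answer both affirmatively with a single set of data.

\subsection{Small scale formation on $\RR^2$ for an open set of data}

We use the same symmetry and sign conditions as the planar theorem of \cite{JYZ}. Let
\[
\cX:=\{\omega\in C_c^1(\RR^2):\ \omega\text{ is odd in }x_2,\ \omega\ge0\text{ on }\RR^2_+\},\qquad \RR^2_+:=\{x_2>0\}.
\]
We identify an odd function with its restriction to $\RR^2_+$. The impulse and the energy,
\[
I(\omega):=\int_{\RR^2_+}x_2\,\omega\,dx,\qquad E(\omega):=\frac12\int_{\RR^2_+}\omega\,(-\Delta)^{-1}\omega\,dx,
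\]
are conserved by \eqref{euler}. Let $\cA$ be the set of measurable $\omega:\RR^2_+\to[0,1]$ with $I(\omega)<\infty$.

\begin{definition}
A \emph{Sadovskii patch} is a maximizer of $E$ among all $\omega\in\cA$ with $I(\omega)=1$.
\end{definition}

Such a maximizer is a pair of uniform vortices of opposite signs, which touch along a segment of the axis $\{x_2=0\}$ and travel to the right. The left end of this segment is a stagnation point in the co-moving frame. We call it the \emph{rear saddle point}. Touching pairs go back to Sadovskii \cite{Sad}. They were constructed rigorously in \cite{CJS,HT}, and their orbital stability was studied in \cite{ACJSW}. We prove the facts that we need in Section~\ref{sec:patch}.

\begin{theorem}[Superquadratic growth for an open set of data]\label{thm:main}
Let $\omega_S$ be a Sadovskii patch with its rear saddle point at the origin. There exist $\delta,r_0>0$ with the following property. Suppose that $\omega_0\in\cX$ satisfies
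\begin{equation}\label{close}
\|\omega_0\|_{L^\infty}\le1,\qquad\int_{\RR^2_+}(1+x_2)\,|\omega_0-\omega_S|\,dx<\delta,
\end{equation}
and that
\begin{equation}\label{positive}
\omega_0>0\ \text{ on }\ [-2r_0,2r_0]\times\{h\}\ \text{ for some }h\in(0,r_0).
\end{equation}
Then the solution of \eqref{euler} with initial vorticity $\omega_0$ satisfies
\begin{equation}\label{integral}
\int_0^\infty\frac{t}{\|\nabla\omega(t)\|_{L^\infty}}\,dt<\infty
\end{equation}
and
\begin{equation}\label{limit}
\lim_{t\to\infty}\frac{\|\nabla\omega(t)\|_{L^p}}{t^{\,2-1/p}}=\infty\qquad\text{for every }1<p\le\infty .
\end{equation}
\end{theorem}

In particular, \eqref{integral} gives $\limsup_{t\to\infty}\|\nabla\omega(t)\|_{L^\infty}/(t^2\log t)=\infty$.

\begin{remark}
Give $\cX$ the norm $\|\omega\|_{L^\infty}+\|(1+x_2)\omega\|_{L^1(\RR^2_+)}$. The data satisfying \eqref{close} with $\|\omega_0\|_{L^\infty}<1$ form an open subset of $\cX$, which contains $C_c^\infty$ functions. Inside this set, \eqref{positive} is an open condition. It is also dense, even in the $C^\infty$ topology: add a small multiple of $x_2\chi$, where $\chi$ is a radial cutoff.
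\end{remark}

The proof identifies the only obstruction to exponential growth. For a time interval $J$, let $\nu(J)$ be the circulation that passes from the dipole into its wake during $J$. The precise definition is in Section~\ref{sec:growth}. It makes $\nu$ a measure on $[0,\infty)$ of total mass at most $\int_{\RR^2_+}\omega_0$.

\begin{theorem}[Exponential growth or perpetual shedding]\label{thm:shed}
Under the assumptions of Theorem~\ref{thm:main}, there is $c=c(\omega_0)>0$ such that
\[
\|\nabla\omega(t)\|_{L^\infty}\ge\frac{c\,t^2}{\nu([t/12,t/2])+t\,e^{-t/12}}\qquad\text{for all }t>0 .
\]
\end{theorem}

Let us explain the proof. We follow the rear saddle point and place a small box around it. Let $m(t)$ be the area of the fluid that has stayed in the box up to time $t$. A version of the flux argument of \cite{Den,JYZ} gives $\|\nabla\omega(t)\|_{L^\infty}\gtrsim t/m(t/2)$. To gain a power of $t$, we must therefore show that $m$ decays.

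At a steady nondegenerate saddle, $m$ decays exponentially. However, orbital stability controls the velocity and not its gradient. Vorticity of size one on a tiny set could cancel the strain and create a pocket in which fluid stays forever. For this reason the arguments of \cite{Den,JYZ} give no decay of $m$. We show that such a pocket has a running cost, using three ingredients.

\begin{enumerate}[label=(\arabic*)]
\item The Sadovskii patch has a corner at its rear saddle point. Hence, at some fixed small scale, the strain is much larger than $\|\omega\|_{L^\infty}$, and this survives perturbation. The Lamb dipole does not have this property.

\item By the sign condition, only vorticity to the left of the saddle point weakens the strain. Once it is well to the left, the strain sends it into the wake, and it never returns. It can therefore be used only once.

\item The difficult part is vorticity that is only slightly to the left. Its own velocity may carry it back to the right, so it is not used up, and its effect may accumulate over arbitrarily many scales. We control it by a lower bound for the strain that is propagated \emph{backward} in time. This relies on an exact cancellation in the self-interaction, and on the favorable sign of the leading term that remains (Lemma~\ref{lem:self}).
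\end{enumerate}

As a result, a pocket of area $m$ costs circulation of order $m$ per unit time. The total circulation is finite, so $\int_0^\infty m(t)\,dt<\infty$.

\begin{remark}
We do not prove exponential growth on the whole open set, because we cannot exclude perpetual shedding. The argument does not apply on $\TT^2$, where the wake comes back. Whether the double exponential bound is attained on $\TT^2$, or on $\RR^2$ with finite energy, remains open.
\end{remark}

\subsection{Organization of the paper}
In Section~\ref{sec:patch} we study the Sadovskii patch and construct a moving frame at its rear saddle point. In Section~\ref{sec:growth} we prove the decay of the trapped area and deduce both theorems. The flux argument is in Appendix~\ref{app}.

\subsection{Notations}
\begin{itemize}
\item Spatial integrals are over $\RR^2_+$ unless another set is indicated. $B_R$ is the disc of radius $R$ centered at the origin, and $e_1=(1,0)$.
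\item We write $\bar y=(y_1,-y_2)$. In products and quotients of points, we identify $\RR^2$ with $\mathbb C$.
\item $C$ and $c$ are positive absolute constants, unless a dependence is indicated.
\end{itemize}

\section{The Sadovskii patch and the moving frame}\label{sec:patch}

\subsection{Preliminaries on the velocity}

The velocity of an odd vorticity is $u[\omega](x)=\int V(x,y)\omega(y)\,dy$, where
\begin{equation}\label{V}
V_1-iV_2=\frac1{2\pi i}\Big(\frac1{x-y}-\frac1{x-\bar y}\Big)=\frac{y_2}{\pi(x-y)(x-\bar y)} .
\end{equation}
Equivalently, $u=(\pa_2\psi,-\pa_1\psi)$ with
\[
\psi(x)=\int G(x,y)\omega(y)\,dy,\qquad G(x,y)=\frac1{4\pi}\log\Big(1+\frac{4x_2y_2}{|x-y|^2}\Big).
\]
We also use
\[
\phi[\omega](x):=\frac{\psi(x)}{x_2}=\int_0^1u_1(x_1,sx_2)\,ds,\qquad U(x_1):=u_1(x_1,0)=\phi(x_1,0).
\]
Since $y_2\le|x-\bar y|$ and $y_2\le x_2+|x-y|$, we have
\begin{equation}\label{kernelbd}
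|V(x,y)|,\ \ \frac{G(x,y)}{x_2}\ \le\ \frac1\pi\min\Big\{\frac1{|x-y|},\frac{y_2}{|x-y|^2}\Big\}.
\end{equation}
Splitting the integral at $|x-y|=I(|\omega|)^{1/3}$ gives
\begin{equation}\label{ubd}
\|\phi[\omega]\|_{L^\infty}\le\|u[\omega]\|_{L^\infty}\le C\,I(|\omega|)^{1/3}\qquad\text{whenever }|\omega|\le1 .
\end{equation}

\begin{lemma}\label{lem:cont}
The fields $u[\omega]$ with $\omega\in\cA$ and $I(\omega)\le2$ have a common modulus of continuity, and each of them tends to zero at infinity. If $\omega_n\rightharpoonup\omega$ weak-$*$ in this class, then $u[\omega_n]\to u[\omega]$ locally uniformly on $\overline{\RR^2_+}$. If in addition $I(\omega_n)\to I(\omega)$, then the convergence is uniform.
\end{lemma}

\begin{proof}
Cut $V$ smoothly at $|x-y|\sim\lambda$ and at $|x-y|\sim1/\lambda$, with $\lambda$ small. By \eqref{kernelbd}, the near and far parts contribute $O(\lambda)$. The middle part is a bounded Lipschitz kernel of bounded range. This gives the modulus of continuity and the local convergence.

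For the other two claims, split each vorticity at $|x|=R$. The inner parts have velocities that decay uniformly at infinity. The outer parts have small impulse for large $R$, uniformly in $n$ if $I(\omega_n)\to I(\omega)$. So \eqref{ubd} applies to them.
\end{proof}

Next we expand the velocity at a point of the axis, in the manner of the key lemma of \cite{KS}. Define
\begin{equation}\label{defA}
k(y):=\frac2\pi\frac{y_1y_2}{|y|^4},\qquad A[\omega](r):=\int_{|y|>r}k(y)\,\omega(y)\,dy .
\end{equation}
We call $A(r)$ the \emph{strain at scale $r$}. Define the remainder kernel
\[
R(y,\eta):=V(y,\eta)-V(0,\eta)-k(\eta)\,(y_1,-y_2)\,1_{\{|\eta|>|y|\}} .
\]

\begin{lemma}\label{lem:expand}
If $|\eta|\ge2|y|$, then
\begin{equation}\label{Rfar}
\begin{aligned}
|R_1(y,\eta)|&\le\frac{C\eta_2|y|^2}{|\eta|^4},&\qquad|R_2(y,\eta)|&\le\frac{Cy_2\eta_2|y|}{|\eta|^4},\\
|R_1(\eta,y)|&\le\frac{Cy_2}{|y|^2},&|R_2(\eta,y)|&\le\frac{Cy_2\eta_2}{|\eta|^3}.
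\end{aligned}
\end{equation}
For $\omega\in\cA$ we have $|A(r)-A(r')|\le C|\log(r/r')|$, and
\begin{equation}\label{expand}
u(y)-u(0)=A(|y|)\,(y_1,-y_2)+\int R(y,\eta)\,\omega(\eta)\,d\eta,
\end{equation}
where $\int|R(y,\eta)|\,d\eta\le C_0|y|$ for an absolute constant $C_0$.
\end{lemma}

\begin{proof}
By \eqref{V}, the function $y\mapsto(V_1-iV_2)(y,\eta)$ is holomorphic for $|y|<|\eta|$ and real on the axis. It is $O(\eta_2|\eta|^{-2})$ for $|y|\le\frac34|\eta|$, and its derivative at $0$ is $k(\eta)$. Taylor's formula gives the first line of \eqref{Rfar}. The second line is read off from \eqref{V}.

The identity \eqref{expand} is the definition of $R$. To bound $\int|R|\,d\eta$, use \eqref{Rfar} for $|\eta|\ge2|y|$ and \eqref{kernelbd} for $|\eta|<2|y|$. The bound on $A$ follows from $|k|\le|y|^{-2}$.
\end{proof}

Applying \eqref{expand} on a vertical line, after a translation, we get
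\begin{equation}\label{vertical}
|u_1(x_1,x_2)-U(x_1)|\le C_0x_2 .
\end{equation}

\subsection{Preliminaries on the Sadovskii patch}

Let $E_*:=\sup\{E(\omega):\omega\in\cA,\ I(\omega)=1\}$. It is finite by \eqref{ubd}. By dilation,
\begin{equation}\label{sharp}
E(\omega)\le E_*\,I(\omega)^{4/3}\qquad\text{for all }\omega\in\cA .
\end{equation}
The next lemma is the concentration--compactness argument used for vortex pairs in \cite{BLL,CJS,ACJSW}.

\begin{lemma}\label{lem:compact}
Let $\omega_n\in\cA$ satisfy $I(\omega_n)\to1$ and $E(\omega_n)\to E_*$. After passing to a subsequence and translating horizontally, $\omega_n$ converges weak-$*$ to a Sadovskii patch $\omega$, and $u[\omega_n]\to u[\omega]$ uniformly.
\end{lemma}

\begin{proof}
Since $2E(\omega_n)=\int x_2\omega_n\phi[\omega_n]$, for large $n$ there are points $x^n$ with $\phi[\omega_n](x^n)\ge E_*$. Splitting \eqref{kernelbd} at distances $\lambda$ and $x_2/2$ gives
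\[
\phi[\omega_n](x)\le C(\lambda+\lambda^{-1}x_2^{-1}+x_2^{-2}),
\]
so the heights $x_2^n$ are bounded. Translate so that $x_1^n=0$, and pass to a weak-$*$ limit $\omega$. By Lemma~\ref{lem:cont}, $\omega\ne0$. Thus $\alpha:=I(\omega)\in(0,1]$.

Again by Lemma~\ref{lem:cont}, the quantity
\[
E(\omega_n)-E(\omega_n1_{B_R^c})=\int_{B_R}x_2\,\omega_n\Big(\phi[\omega_n]-\frac12\phi[\omega_n1_{B_R}]\Big)dx
\]
converges to the same expression for $\omega$, which is at most $E(\omega)$. Apply \eqref{sharp} to $\omega_n1_{B_R^c}$, then let $n\to\infty$ and $R\to\infty$. We obtain
\[
E_*\le E(\omega)+E_*(1-\alpha)^{4/3}\le E_*\big(\alpha^{4/3}+(1-\alpha)^{4/3}\big).
\]
Hence $\alpha=1$ and $E(\omega)=E_*$. The uniform convergence follows from Lemma~\ref{lem:cont}.
\end{proof}

\begin{lemma}\label{lem:patch}
Let $c_*:=\frac43E_*$. Every Sadovskii patch has bounded support, and is a traveling wave with velocity $c_*e_1$. The equation $U=c_*$ has exactly two solutions, and the left one is by definition the rear saddle point.

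Let $\cS$ be the set of Sadovskii patches whose rear saddle point is the origin. There is $s_0\in(0,1]$ such that the following hold uniformly over $\cS$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u(x)\to0$ as $|x|\to\infty$.
\item $\pa_1\phi\ge0$ for $x_1\le s_0$. For each $N\ge1$, $\pa_1\phi\ge c(N)>0$ on $[-N,s_0]\times(0,1]$.
\item $A(r)\to\infty$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. Shape.} Let $\omega$ be a maximizer and put $\Psi:=\psi-c_*x_2$. Differentiating \eqref{sharp} along the segment from $\omega$ to any $\omega'\in\cA$ gives $\int\Psi\,(\omega'-\omega)\le0$. So $\omega=1$ a.e.\ on $\{\Psi>0\}$ and $\omega=0$ a.e.\ on $\{\Psi<0\}$. Also $\omega=-\Delta\Psi=0$ a.e.\ on $\{\Psi=0\}$. Thus
\[
\omega=1_{\{\Psi>0\}}=1_{\{\phi>c_*\}},
\]
and this set is bounded because $\phi\to0$ at infinity. The field $\omega(u-c_*e_1)=(\pa_2\Psi_+,-\pa_1\Psi_+)$ is divergence free, so $\omega(x-c_*te_1)$ is a weak solution of \eqref{euler}.

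For fixed heights, $G$ is strictly decreasing in $|x_1-y_1|$. We use the strict rearrangement inequality \cite[Theorem 3.9]{LL}. It says that the pairing of two sets of positive finite measure against a strictly symmetric decreasing kernel increases strictly under symmetrization, unless the sets are intervals with a common center. Applied to pairs of horizontal slices, it shows that after a translation
\[
\omega=1_{\{|x_1|<l(x_2)\}}
\]
for some function $l\ge0$. We use this centered position until Step 3.

\smallskip
\textbf{Step 2. Monotonicity.} Let $d_\pm:=|x-(\pm l(y_2),y_2)|$. For $x_1<0$,
\[
\pa_1\psi(x)=\frac1\pi\int_0^\infty\int_{d_-^2}^{d_+^2}\frac{x_2y_2}{s(s+4x_2y_2)}\,ds\,dy_2,\qquad d_+^2-d_-^2=4|x_1|\,l(y_2).
\]
Since $\int2l(y_2)y_2\,dy_2=1$, this gives
\begin{equation}\label{mono}
\pa_1\phi(x)\ge c(R)|x_1|\qquad\text{if }x_1<0\text{ and both }x\text{ and the patch lie in }B_R .
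\end{equation}
So the even function $U$ is strictly increasing on $(-\infty,0]$.

The function $U$ is the integral of the Poisson kernels $y_2/(\pi|x-y|^2)$ against $\omega$, so $\int_\RR U=\int\omega$. Moreover $\int\omega(u_1-c_*)=\int\pa_2\Psi_+=0$. As in \cite{ISG}, only the image term in \eqref{V} contributes to $\int\omega u_1$. The semigroup property of the Poisson kernel then gives
\[
c_*\int\omega=\frac1{2\pi}\iint\frac{x_2+y_2}{|x-\bar y|^2}\,\omega(x)\omega(y)\,dx\,dy=\frac12\int_\RR U^2\le\frac{U(0)}2\int\omega .
\]
Hence $U(0)\ge2c_*$, and $U=c_*$ has exactly two solutions $\pm b$.

Take a sequence of centered maximizers. The translations in Lemma~\ref{lem:compact} are bounded, since $U(0)\ge2c_*$ and the limit velocity decays. So the velocities of centered maximizers are precompact for uniform convergence. They therefore decay uniformly, the supports are uniformly bounded, and $b$ is bounded above. By equicontinuity, $b\ge2s_0$ for some $s_0\in(0,1]$. Together with \eqref{mono}, this proves (a) and (b).

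\smallskip
\textbf{Step 3. The corner.} By \eqref{vertical}, $|\phi(-b,x_2)-c_*|\le C_0x_2$. By \eqref{mono}, it follows that $|l(x_2)-b|\le Cx_2$ for all small $x_2$, uniformly over the maximizers. Move the rear saddle point to the origin, so that the slices become $(b-l,b+l)$. The integral of $|k|$ over $\{|y|>r,\ y_2\le r\}$ is bounded, so
\[
A(r)\ge\frac1\pi\int_r^\infty\Big(\frac{y_2}{(b-l)^2+y_2^2}-\frac{y_2}{(b+l)^2+y_2^2}\Big)dy_2-C .
\]
The integrand is nonnegative, and it is at least $c/y_2-C$ for small $y_2$. This proves (c).
\end{proof}

\subsection{Constructing the moving frame}

As in \cite{JYZ}, we work in a frame that follows the dipole. We center it at a fluid particle on the axis, so that \eqref{expand} applies exactly. Given a solution of $\dot X(t)=u_1(t,X(t),0)$, put
\begin{equation}\label{frame}
\Omega(t,y):=\omega(t,y+X(t)e_1),\qquad v(t,y):=u(t,y+X(t)e_1)-\dot X(t)e_1 .
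\end{equation}
Then $\pa_t\Omega+v\cdot\nabla\Omega=0$ and $v=u[\Omega]-u[\Omega](0)$. We write $A(r,t):=A[\Omega(t)](r)$. A \emph{particle} means a solution of $\dot y=v(t,y)$.

\begin{proposition}\label{prop:frame}
Let $\omega_S\in\cS$ and $K>0$. There are $r_0,\kappa,\delta>0$ such that, whenever $\omega_0\in\cX$ satisfies \eqref{close}, one can choose $X$ with $|X(0)|\le r_0$ and with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $A(r_0,t)\ge K$ for all $t\ge0$.
\item A particle that lies on $\Gamma:=\{-r_0\}\times[0,r_0]$ at some time $s\ge0$ satisfies $\dot y_1\le-\kappa$ at all times $t\ge s$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. Stability on unit time intervals.} Let $\ep>0$. We claim that if $\delta$ is small, there are $z_n\in\RR$ and $\omega^n\in\cS$ for $n\ge0$, with $z_0=0$ and $\omega^0=\omega_S$, such that
\begin{equation}\label{unit}
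\big\|u\big(t,\cdot+(z_n+c_*(t-n))e_1\big)-u[\omega^n]\big\|_{L^\infty}\le\ep\qquad\text{for }n\le t\le n+1 .
\end{equation}
Otherwise there are solutions $\omega_j$ with $\delta_j\to0$, and integers $n_j$ at which this fails. By conservation, $I(\omega_j(n_j))\to1$ and $E(\omega_j(n_j))\to E_*$. By Lemma~\ref{lem:compact}, after translation a subsequence of $\omega_j(n_j)$ converges weak-$*$ to some $\omega^*\in\cS$. If $n_j=0$, no translation is needed and $\omega^*=\omega_S$.

The functions $\omega_j(n_j+\cdot)$ are bounded in $L^1\cap L^\infty$ and weak-$*$ equicontinuous in time. By Lemma~\ref{lem:cont}, every limit is a weak solution of \eqref{euler} with data $\omega^*$. Weak solutions with vorticity bounded in $L^1\cap L^\infty$ are unique \cite{Yud}, so the limit is the traveling wave. The last part of Lemma~\ref{lem:cont} now gives uniform convergence of the velocities on the unit time interval. This is a contradiction.

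\smallskip
\textbf{Step 2. Choice of the particle.} Let $U^n$ be the axis velocity of $\omega^n$. By Lemma~\ref{lem:patch}(b), there is $c_1\in(0,1]$ such that
\[
U^n(s)-c_*\ge c_1s\ \ (0\le s\le s_0),\qquad U^n(s)-c_*\le-c_1\min\{|s|,s_0\}\ \ (s\le0).
\]
Put $\gamma_n:=z_{n+1}-z_n-c_*$. At $t=n+1$, \eqref{unit} gives $|U^n(s+\gamma_n)-U^{n+1}(s)|\le2\ep$ for all $s$. Take $s=0$ if $\gamma_n\le0$, and $s=-\gamma_n$ otherwise. For small $\ep$ we get $|\gamma_n|\le2\ep/c_1$.

Let $\sigma:=4\ep/c_1^2$, and assume $2\sigma<s_0$. For a trajectory $X$ on the axis and $t\in[n,n+1]$, put $s(t):=X(t)-z_n-c_*(t-n)$. By \eqref{unit},
\[
\frac{d}{dt}|s|\ge c_1\sigma-\ep\ge\frac{3\ep}{c_1}\qquad\text{whenever }\sigma\le|s|\le s_0 .
\]
Hence the flow from time $n$ to time $n+1$ maps $J_n:=[z_n-\sigma,z_n+\sigma]$ onto an interval containing $J_{n+1}$. By nested compactness, there is a trajectory with $X(n)\in J_n$ for all $n$. It satisfies $|s(t)|<2\sigma$ on $[n,n+1]$, since otherwise $|s(n+1)|\ge2\sigma>\sigma+|\gamma_n|$.

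Put $v^n:=u[\omega^n]-c_*e_1$. By \eqref{unit} and equicontinuity,
\begin{equation}\label{vclose}
\|v(t)-v^n\|_{L^\infty}\le\ep'\qquad\text{for }n\le t\le n+1,
\end{equation}
where $\ep'\to0$ as $\ep\to0$.

\smallskip
\textbf{Step 3. Conclusion.} By Lemma~\ref{lem:patch}, we can fix $r_0\le s_0$ and $N>1$ such that every patch in $\cS$ has $A(r_0)\ge K+2C_0+1$, and has $|u|\le c_*/2$ for $x_1\le-N$. Comparing $v$ with $v^n$ at $(r_0,0)$ and using \eqref{expand}, we get $A(r_0,t)\ge K+1-\ep'/r_0$. This proves (a) for small $\ep$.

By \eqref{expand}, the monotonicity of $U^n$ and \eqref{vertical}, we have $v_1^n\le-r_0$ on $(-\infty,-r_0]\times[0,r_0]$. Also $v^n_1\le-c_*/2$ for $y_1\le-N$. Finally $v^n_2=-y_2\pa_1\phi\le-c(N)r_0$ on $[-N,-r_0]\times\{r_0\}$. For small $\ep$, \eqref{vclose} shows that $v$ satisfies these three inequalities with half the constants. So the \emph{wake}
\[
\big((-\infty,-r_0]\times[0,r_0]\big)\cup\{y_1\le-N\}
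\]
is forward invariant, and in it $v_1\le-\kappa$ with $\kappa:=\min\{r_0/2,c_*/4\}$. This proves (b). We also have $|X(0)|\le\sigma\le r_0$ for small $\ep$.
\end{proof}

\section{Superquadratic growth on the whole plane}\label{sec:growth}

Throughout this section we work in the frame \eqref{frame}, and assume (a) and (b) of Proposition~\ref{prop:frame}. The constant $K$ is a large absolute constant, to be fixed below. None of the constants $C$ depends on $K$ or $r_0$. Define the box
\[
Q:=(-r_0,r_0)\times[0,r_0),
\]
whose left side is $\Gamma$. Let $m(t)$ be the area of the set of particles that stay in $Q$ during $[0,t]$.

By (b), each particle meets $\Gamma$ at most once. For a time interval $J$, let $\nu(J)$ be the integral of $\Omega(0)$ over the particles that meet $\Gamma$ at a time in $J$. Then $\nu$ is a measure of total mass at most $\int\omega_0$. The key estimate is the following.

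\begin{proposition}\label{prop:area}
If $K$ is large enough, then for all $T>0$,
\[
m(3T)\le8\pi\Big(\frac{\nu([T/2,3T])}T+r_0^2e^{-T/2}\Big).
\]
\end{proposition}

\subsection{A lower bound for the strain}

Let $\cL:=y_1\pa_1-y_2\pa_2$ be the derivative along the linear saddle. Put
\[
\theta(y):=\frac{y_1}{|y|},\qquad\cC:=\{\theta\le-1/4\}.
\]
We modify the kernel $k$ on the left of the vertical axis. With $(y_1)_-=\max\{-y_1,0\}$, define
\[
f:=k-g,\qquad g:=\frac6\pi\frac{(y_1)_-^3\,y_2}{|y|^6},\qquad D:=\theta^2|k|=\frac2\pi\frac{|\theta|^3y_2}{|y|^3}.
\]
Then $0\le g\le3D$. We have $f=k$ for $\theta\ge0$, and $f=(1+3\theta^2)k$ for $\theta<0$. Since $\cL k=(4-8\theta^2)k$ and $\cL\theta^2=4\theta^2(1-\theta^2)$, we find
\[
\cL f-4f=-8D\quad(\theta\ge0),\qquad\cL f-4f=-(4-36\theta^2)D\quad(\theta<0).
\]
Therefore
\begin{equation}\label{Lf}
\cL f\le4f-D+C|y|^{-2}1_\cC .
\end{equation}

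Fix a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. For $0<\rho\le r_0$, put
\[
F_\rho(y):=f(y)\,\zeta\Big(\frac{|y|}\rho\Big)\zeta\Big(\frac{r_0}{|y|}\Big),\qquad\beta(\rho,t):=\int F_\rho\,\Omega(t)\,dy,
\]
and
\[
\cO:=\{\rho\le|y|\le r_0\},\qquad\cD:=\int_\cO D\,\Omega\,dy .
\]
The function $\beta$ is $C^1$. By \eqref{expand},
\begin{equation}\label{dbeta}
\pa_t\beta=\int A(|y|)\,\cL F_\rho\,\Omega\,dy+\iint\nabla F_\rho(y)\cdot R(y,\eta)\,\Omega(y)\Omega(\eta)\,dy\,d\eta .
\end{equation}
A direct estimate of the double integral costs a constant for each dyadic scale in $\cO$. The next lemma removes this loss. The bound is one-sided.

\begin{lemma}[Self-interaction]\label{lem:self}
If $0\le\Omega\le1$, the double integral in \eqref{dbeta} is at most $C(1+\cD)$.
\end{lemma}

\begin{proof}
Write $F=F_\rho$. We symmetrize, as in \cite{Del}. The double integral equals $\frac12\iint H_F\,\Omega\,\Omega$, where
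\[
H_F(y,\eta):=\nabla F(y)\cdot R(y,\eta)+\nabla F(\eta)\cdot R(\eta,y).
\]
We define $H_f$, $H_k$ and $H_g$ in the same way. Put $\xi:=y-\eta$ and $q:=y_2\eta_2/|y-\bar\eta|^2$. By \eqref{V},
\begin{equation}\label{V12}
V_1(y,\eta)=\frac{\eta_2\,(\xi_1^2+\eta_2^2-y_2^2)}{\pi|\xi|^2|y-\bar\eta|^2},\qquad V_2(y,\eta)=\frac{2q\,\xi_1}{\pi|\xi|^2}.
\end{equation}
In Steps 1 and 2 we may assume $|y|<|\eta|$, by symmetry.

\smallskip
\textbf{Step 1. A bound for all pairs.} We claim that
\begin{equation}\label{crude}
|H_F(y,\eta)|\le\frac{Cq}{|y|^2|\eta|^2}.
\end{equation}
Write $\pa_1F=y_2\varphi$. Then
\[
|\varphi|+|y||\nabla\varphi|\le C|y|^{-4},\qquad|\pa_2F|+|y||\nabla\pa_2F|\le C|y|^{-3}.
\]
If $|\eta|\ge2|y|$, then \eqref{crude} follows from these bounds and \eqref{Rfar}. Otherwise, scale to $|y|=1$. By \eqref{V12}, the part of $H_F$ coming from $V(y,\eta)$ and $V(\eta,y)$ is
\[
\frac q{\pi|\xi|^2}\Big[(\varphi(y)+\varphi(\eta))\xi_1^2-(\varphi(y)-\varphi(\eta))(y_2^2-\eta_2^2)+2(\pa_2F(y)-\pa_2F(\eta))\xi_1\Big],
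\]
which is $O(q)$. The remaining terms are $O(y_2\eta_2)=O(q)$.

\smallskip
\textbf{Step 2. A better bound near the vertical axis.} We claim that there is an absolute $\theta_0>0$ such that, with $\Theta:=|\theta(y)|+|\theta(\eta)|$,
\begin{equation}\label{fine}
H_f(y,\eta)\le\frac{C\Theta^2}{|y|\,|\eta|^3}\qquad\text{if }|\theta(y)|,|\theta(\eta)|\le\theta_0 .
\end{equation}

We first compute $H_k$ exactly. Let $W(y,\eta):=V(y,\eta)-V(0,\eta)$. Since $k=-\frac1\pi\operatorname{Im}y^{-2}$, \eqref{V} gives
\[
\pa_1k(y)W_1(y,\eta)-\pa_2k(y)W_2(y,\eta)=-\frac1{\pi^2}\operatorname{Re}\Big[\frac1{y^2\eta(y-\eta)}-\frac1{y^2\bar\eta(y-\bar\eta)}\Big].
\]
Add the same expression with $y$ and $\eta$ exchanged. The singular denominators cancel, and the sum is
\[
\frac1{\pi^2}\operatorname{Re}\big[y^{-2}(\eta^{-2}-\bar\eta^{-2})\big]=-2k(y)k(\eta).
\]
Now $W_2=V_2$ is antisymmetric in $(y,\eta)$, and $\cL k=-2k-2y_2\pa_2k$ by homogeneity. Hence
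\begin{equation}\label{Hk}
H_k=2\big(\pa_2k(y)-\pa_2k(\eta)\big)V_2(y,\eta)+2y_2\,\pa_2k(y)\,k(\eta).
\end{equation}
The horizontal velocity has dropped out. We will use the bounds
\[
|k|\le C|\theta||y|^{-2},\qquad|\pa_2k|\le C|\theta||y|^{-3},\qquad|\nabla g|\le C\theta^2|y|^{-3}.
\]

Suppose $|\eta|\ge2|y|$. By \eqref{V12},
\[
|V_2(y,\eta)|\le\frac{C\Theta|y|}{|\eta|^2},\qquad|V_2(y,\eta)+y_2k(\eta)|\le\frac{C\Theta|y|^2}{|\eta|^3}.
\]
So \eqref{Hk} gives $|H_k|\le C\Theta^2|y|^{-1}|\eta|^{-3}$. By \eqref{Rfar}, $|H_g|$ satisfies the same bound. This proves \eqref{fine} in this case.

Suppose instead that $1=|y|<|\eta|<2$. Then $c\le q\le\frac14$. On the vertical axis, $\pa_1\pa_2k=-6/(\pi y_2^4)$ and $\pa_2^2k=0$. So if $\theta_0$ is small, we have $\pa_1\pa_2k\le-c$ and $|\pa_2^2k|\le C\Theta$ on the segment from $y$ to $\eta$. By \eqref{Hk} and \eqref{V12},
\[
H_k\le-c\,\frac{\xi_1^2}{|\xi|^2}+C\Theta\frac{|\xi_1|}{|\xi|}+C\Theta^2 .
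\]
On the same segment, $|\pa_1^2g|\le C\Theta$ and $|\nabla g|+|\nabla\pa_2g|\le C\Theta^2$. Moreover $R(y,\eta)$ and $-R(\eta,y)$ both equal $\xi^\perp/(2\pi|\xi|^2)+O(1)$. Therefore
\[
|H_g|\le C\Theta\frac{|\xi_1|}{|\xi|}+C\Theta^2 .
\]
By Young's inequality, the negative term in the bound for $H_k$ absorbs both mixed terms. So $H_f=H_k-H_g\le C\Theta^2$, which proves \eqref{fine}.

\smallskip
\textbf{Step 3. Integration.} We split the pairs into three groups.

First, consider the pairs with a point outside $\cO$. If $H_F\ne0$, then after reordering, $y$ lies in $\{\rho/2\le|y|\le2r_0\}$ and $\eta\notin\cO$. We have $q\le C\min\{|y|/|\eta|,|\eta|/|y|\}$. So by \eqref{crude}, these pairs contribute at most $C$.

Second, consider the pairs in $\cO\times\cO$ with a point $y$ such that $|\theta(y)|>\theta_0$. We have $\int q\,|\eta|^{-2}d\eta\le Cy_2/|y|$, and $y_2|y|^{-3}\le CD(y)$ at such a point. By \eqref{crude}, these pairs contribute at most $C\cD$.

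For the remaining pairs $H_F=H_f$, and \eqref{fine} applies. Let
\[
S_j:=\cO\cap\{|\theta|\le\theta_0\}\cap\{2^j\le|y|<2^{j+1}\},\qquad d_j:=\int_{S_j}D\,\Omega\,dy .
\]
On $S_j$ we have $D\ge c|\theta|^3|y|^{-2}$. Split $S_j$ at $|\theta|=d_j^{1/4}$ and use $\Omega\le1$ on the narrow part. This gives
\[
\int_{S_j}\frac{\Omega}{|y|^2}\,dy\le Cd_j^{1/4},\qquad\int_{S_j}\frac{\theta^2\,\Omega}{|y|^2}\,dy\le Cd_j^{3/4}.
\]
So these pairs contribute at most $C\sum_{i,j}2^{-|i-j|}d_i^{3/4}d_j^{1/4}\le C\cD$.
\end{proof}

We can now show that $\beta$ has a lower barrier in backward time, provided there is little vorticity in the cone $\cC$.

\begin{lemma}[Backward barrier]\label{lem:barrier}
There is an absolute constant $L$ such that the following holds if $K$ is large enough. We always have $\beta(r_0,t)>-L$. Fix $t$ and $\rho\in(0,r_0]$, and suppose that
\[
\beta(r,t)\ge-L\qquad\text{for all }r\in[\rho,r_0].
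\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item Then $A(r,t)\ge K/2$ for all $r\in[\rho,2r_0]$.
\item Suppose also that $\beta(\rho,t)=-L$ and
\begin{equation}\label{leftmass}
\int_{\cC\cap B_r}\Omega(t)\,dy\le10\rho\,r\qquad\text{for all }r\in[\rho,r_0].
\end{equation}
Then $(\pa_t+\rho\,\pa_\rho)\beta(\rho,t)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A_0:=A(r_0,t)\ge K$ and $B(r):=\int_{r<|y|<r_0}f\,\Omega$. Since $|f|\le C|y|^{-2}$,
\[
|\beta(r,t)-B(r)|\le C,\qquad|\rho\,\pa_\rho\beta|\le C .
\]
In particular $\beta(r_0,t)>-L$ if $L$ is large. For $r\in[\rho,r_0]$,
\begin{equation}\label{ABg}
A(r)=A_0+B(r)+\int_{r<|y|<r_0}g\,\Omega\,dy\ \ge\ A_0-L-C\ \ge\ A_0/2,
\end{equation}
if $K$ is large compared with $L$. For $r\in[r_0,2r_0]$ we have $A(r)\ge A_0-C$. This proves (a).

For (b), note that $|B(\rho)+L|\le C$, and $B(\rho)-B(r)\le C$ for $r\in[\rho,r_0]$. By \eqref{ABg} and Fubini's theorem,
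\begin{align*}
\int_\cO A(|y|)f\,\Omega\,dy&=A_0B(\rho)+\frac12B(\rho)^2+\int_\cO\big(B(\rho)-B(|y|)\big)g\,\Omega\,dy\\
&\le-A_0L+\frac12(L+C)^2+C(A_0+\cD).
\end{align*}
Since $B(\rho)\le0$, \eqref{ABg} also gives $0<A(\rho)\le A_0+3\cD$. Hence $A(|y|)\le A_0+3\cD+C\log(|y|/\rho)$ on $\cO$. Summing \eqref{leftmass} over dyadic shells, we get
\[
\int_{\cC\cap\cO}A(|y|)\,\frac{\Omega}{|y|^2}\,dy\le C(A_0+\cD)\sum_{j\ge0}(1+j)2^{-j}\le C(A_0+\cD).
\]
In the two cutoff regions $\rho/2\le|y|\le\rho$ and $r_0\le|y|\le2r_0$, we have $|\cL F_\rho|\le C|y|^{-2}$ and $|A|\le C(A_0+\cD)$. They contribute at most $C(A_0+\cD)$ to the first integral in \eqref{dbeta}.

On $\cO$, multiply \eqref{Lf} by $A(|y|)\ge A_0/2$. Together with Lemma~\ref{lem:self}, the estimates above give
\[
(\pa_t+\rho\,\pa_\rho)\beta\le-4A_0L+2(L+C)^2-\frac12A_0\cD+C(A_0+\cD).
\]
Choose $L$ larger than all these constants $C$, and then take $K\ge100L$. The right side is then negative.
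\end{proof}

\subsection{Proof of Proposition~\ref{prop:area}}

We first record how particles move where the strain is large. If $K$ is large and $A(|y|,t)\ge K/2$, then \eqref{expand} gives
\begin{equation}\label{cones}
\begin{aligned}
\tfrac d{dt}|y_1|&\ge2|y_1|&&\text{if }|\theta|\ge1/4,\\
\dot y_2&\le-2y_2&&\text{if }y_2\ge|y|/2,\\
\tfrac d{dt}\theta^2&>0&&\text{if }|\theta|=1/4 .
\end{aligned}
\end{equation}
Since $A(r,t)\ge K-C$ for $r\in[r_0,2r_0]$, these inequalities always apply on the top and the vertical sides of $Q$. So at all times,
\begin{equation}\label{flux}
\begin{gathered}
v\text{ points strictly outward on the vertical sides of }Q,\\
\text{and strictly inward on its top.}
\end{gathered}
\end{equation}

Fix $T>0$, and put
\[
\ell:=\nu([T/2,3T]),\qquad\rho_0:=\max\{(\ell/T)^{1/2},\,r_0e^{-T/4}\}.
\]
It suffices to show that $m(3T)\le8\pi\rho_0^2$. This is trivial if $\rho_0\ge r_0$. So assume $\rho_0<r_0$, and let $\tau:=\log(r_0/\rho_0)\le T/4$.

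\medskip
\noindent\textbf{Step 1. Choice of a quiet time.} Consider the particles that meet $\Gamma$ at a time $t_w\in[T/2,3T]$. For each of them, define the \emph{departure time} $t_d$ as the smallest $s\in[0,t_w]$ such that
\begin{equation}\label{depart}
-y_1\ge\rho_0\quad\text{and}\quad\tfrac d{dt}|y_1|\ge|y_1|\qquad\text{on }[s,t_w].
\end{equation}
By \eqref{cones}, the value $s=t_w$ is admissible. The time $t_w$ depends continuously on the particle, so $t_d$ is lower semicontinuous and hence measurable.

Let $\tilde\nu$ be the image under $t_d$ of the measure $\Omega(0)\,dy$ on these particles. Its total mass is $\ell$. By averaging over $[T,2T]$, we find $t_0\in[T,2T]$ such that
\begin{equation}\label{quiet}
\int e^{-|s-t_0|}\,d\tilde\nu(s)\le\frac{2\ell}T\le2\rho_0^2 .
\end{equation}
Define
\[
\varrho(t):=\rho_0e^{|t-t_0|},\qquad\cG:=\{(r,t):\ |t-t_0|\le\tau,\ \varrho(t)\le r\le r_0\}.
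\]
Note that $\varrho(t_0\pm\tau)=r_0$ and $[t_0-\tau,t_0+\tau]\subset[T/2,3T]$.

\medskip
\noindent\textbf{Step 2. We have $\beta>-L$ on $\cG$.} Suppose not. Let $t_*$ be the largest time at which $\beta(\rho,t_*)\le-L$ for some $(\rho,t_*)\in\cG$. Since $\beta(r_0,\cdot)>-L$, we have $\rho<r_0$ and $t_*<t_0+\tau$.

If $(r,t_*)\in\cG$ and $r<r_0$, then the curve $(re^{t-t_*},t)$ lies in $\cG$ for $t$ slightly larger than $t_*$. On this curve $\beta>-L$ for $t>t_*$. It follows that $\beta\ge-L$ on $\cG\cap\{t\ge t_*\}$, that $\beta(\rho,t_*)=-L$, and that
\begin{equation}\label{contra}
(\pa_t+\rho\,\pa_\rho)\beta(\rho,t_*)\ge0 .
\end{equation}
By Lemma~\ref{lem:barrier}(a), the inequalities \eqref{cones} hold for $t_*\le t\le t_0+\tau$ and $\varrho(t)\le|y|\le2r_0$.

Now take a particle which at time $t_*$ lies in $\cC$ and satisfies $4\varrho(t_*)<|y|<r\le r_0$. Then $|y_1|>\varrho$ at that time. As long as the particle is in $Q$, \eqref{cones} keeps it in $\cC$ and makes $|y_1|/\varrho$ increase. So it leaves $Q$ before time $t_0+\tau$, and by \eqref{flux} it leaves through $\Gamma$.

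Thus \eqref{depart} holds with $s=t_*$. Consequently $t_d\le t_*$ and $\rho_0e^{t_*-t_d}\le r$. By \eqref{quiet}, the circulation of all such particles is at most
\[
\tilde\nu\big([t_*-\log(r/\rho_0),\,t_*]\big)\le2\rho_0^2\,e^{|t_*-t_0|}\,\frac r{\rho_0}=2\varrho(t_*)\,r\le2\rho\,r .
\]
The rest of $\cC\cap B_r$ has area at most $\frac\pi2\min\{r,4\rho\}^2\le2\pi\rho r$. So \eqref{leftmass} holds at time $t_*$. Lemma~\ref{lem:barrier}(b) now contradicts \eqref{contra}.

\medskip
\noindent\textbf{Step 3. The trapped set.} By Step 2 and Lemma~\ref{lem:barrier}(a), the inequalities \eqref{cones} hold for $|t-t_0|\le\tau$ and $\varrho(t)\le|y|\le2r_0$. Take a particle that stays in $Q$ during $[t_0-\tau,t_0+\tau]$, and suppose that $|y(t_0)|>4\rho_0$.

If $|\theta|\ge1/4$ at time $t_0$, this remains true forward in time, and $|y_1|>\varrho(t)$. Then $|y_1|>r_0$ at time $t_0+\tau$. If $|\theta|<1/4$ at time $t_0$, this remains true backward in time, and $y_2>\varrho(t)$. Then $y_2>r_0$ at time $t_0-\tau$. Both are impossible.

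So every such particle lies in the closed half-disc of radius $4\rho_0$ at time $t_0$. The flow preserves area, and hence $m(3T)\le m(t_0+\tau)\le8\pi\rho_0^2$. \qed

\subsection{Proof of superquadratic growth}

\begin{proof}[\textbf{\textup{Proof of Theorems~\ref{thm:main} and~\ref{thm:shed}}}]
Fix $K$ as in Proposition~\ref{prop:area}, and take $r_0,\kappa,\delta$ and $X$ from Proposition~\ref{prop:frame}. Since $|X(0)|\le r_0$, assumption \eqref{positive} gives $\Omega(0)\ge\mu$ on $[-r_0,r_0]\times\{h\}$ for some $\mu>0$. By \eqref{flux} and Proposition~\ref{prop:frame}(b), Lemma~\ref{lem:flux} applies. It gives
\begin{equation}\label{final}
\|\nabla\omega(t)\|_{L^p}\ge\frac{\mu\kappa t}{2\,m(t/2)^{1-1/p}}\qquad\text{for }t>0,\ 1\le p\le\infty .
\end{equation}
Taking $p=\infty$ and using Proposition~\ref{prop:area} with $T=t/6$ proves Theorem~\ref{thm:shed}.

Next, by Fubini's theorem,
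\[
\int_0^\infty\nu([T/2,3T])\,\frac{dT}T\le\log6\int\omega_0\,dx .
\]
So Proposition~\ref{prop:area} gives $\int_0^\infty m(t)\,dt<\infty$. With \eqref{final}, this proves \eqref{integral}. Since $m$ is nonincreasing and integrable, $t\,m(t)\to0$ as $t\to\infty$. With \eqref{final}, this proves \eqref{limit}.
\end{proof}

\appendix

\section{Gradient growth from the decay of the trapped area}\label{app}

The following lemma is a version of the flux argument of \cite{Den} and \cite[Appendix A]{JYZ}. It keeps track of the trapped area, and it uses the wake to give a bound at every time.

\begin{lemma}\label{lem:flux}
Let $\Omega$, $v$, $Q$ and $m$ be as in Section~\ref{sec:growth}. Assume \eqref{flux} and property \textup{(b)} of Proposition~\ref{prop:frame}. If $\Omega(0)\ge\mu>0$ on $[-r_0,r_0]\times\{h\}$ for some $h\in(0,r_0)$, then
\[
\|\nabla\Omega(t)\|_{L^p}\ge\frac{\mu\kappa t}{2\,m(t/2)^{1-1/p}}\qquad\text{for all }t>0,\ 1\le p\le\infty .
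\]
\end{lemma}

\begin{proof}
Fix $t>0$. Consider the particles that start in $P:=(-r_0,r_0)\times[0,h)$ and whose first exit from $Q$ is through $\Gamma$, before time $t$. Let $Z$ be the set of their positions at time $t$. It is bounded, and by \eqref{flux} it is relatively open in $\overline{\RR^2_+}$.

Let $r_0<s<r_0+\kappa t/2$. On the axis, the origin is fixed, and the particle starting at $(-r_0,0)$ has $y_1\le-r_0-\kappa t$ at time $t$. So $(-s,0)\in Z$. Let $Y(s)>0$ be the largest number such that $\{-s\}\times[0,Y(s))\subset Z$.

Each particle on this segment met $\Gamma$ at a time $t'$ with $r_0+\kappa(t-t')\le s$. So $t'>t/2$, and the particle stayed in $Q$ during $[0,t/2]$. The union $Z'$ of all these segments therefore has area at most $m(t/2)$.

The particle at $(-s,Y(s))$ is a limit of particles on the segment. So it starts in $\overline P$, and it stays in $\overline Q$ until it meets $\Gamma$ at a time in $(t/2,t)$. By \eqref{flux}, it touches neither the top nor the vertical sides of $Q$ before that time. It does not belong to $Z$, so it must start on $[-r_0,r_0]\times\{h\}$. Thus $\Omega(t,-s,Y(s))\ge\mu$, while $\Omega(t,-s,0)=0$ by oddness.

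Integrating $\pa_2\Omega$ along the segments and applying H\"older's inequality, we obtain
\[
\frac{\mu\kappa t}2\le\int_{Z'}|\pa_2\Omega(t)|\,dy\le\|\nabla\Omega(t)\|_{L^p}\,m(t/2)^{1-1/p}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACJSW} K. Abe, K. Choi, I.-J. Jeong, Y.-J. Sim and K. Woo, \emph{Existence and stability of Sadovskii vortices: from patch to smooth vortices}, preprint (2025).

\bibitem{AS} T. Alazard and A. R. Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. 127 (1994).

\bibitem{BLL} G. R. Burton, H. J. Nussenzveig Lopes and M. C. Lopes Filho, \emph{Nonlinear stability for steady vortex pairs}, Comm. Math. Phys. 324 (2013).

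\bibitem{CS} S. Chen and Y. Sun, \emph{Remarks on linear growth of vorticity gradients and support diameters for 2D Euler flow in half-plane}, arXiv:2605.31541.

\bibitem{CZ} X. Chen and Z. Zhang, \emph{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem{CJ} K. Choi and I.-J. Jeong, \emph{Infinite growth in vorticity gradient of compactly supported planar vorticity near Lamb dipole}, Nonlinear Anal. Real World Appl. 65 (2022).

\bibitem{CJS} K. Choi, I.-J. Jeong and Y.-J. Sim, \emph{On existence of Sadovskii vortex patch: a touching pair of symmetric counter-rotating uniform vortices}, Ann. PDE (2025).

\bibitem{Del} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).

\bibitem{Den} S. A. Denisov, \emph{Infinite superlinear growth of the gradient for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst. 23 (2009).

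\bibitem{HT} D. Huang and J. Tong, \emph{Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation}, Arch. Ration. Mech. Anal. (2025).

\bibitem{ISG} D. Iftimie, T. C. Sideris and P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999).

\bibitem{JYZ} I.-J. Jeong, Y. Yao and T. Zhou, \emph{Superlinear gradient growth for 2D Euler equation without boundary}, arXiv:2507.15739.

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{Sad} V. S. Sadovskii, \emph{Vortex regions in a potential stream with a jump of Bernoulli's constant at the boundary}, J. Appl. Math. Mech. 35 (1971).

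\bibitem{Wo} W. Wolibner, \emph{Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long}, Math. Z. 37 (1933).

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\bibitem{Z} A. Zlato\v s, \emph{Exponential growth of the vorticity gradient for the Euler equation on the torus}, Adv. Math. 268 (2015).

\end{thebibliography}

\end{document}
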